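\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\md}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}[1]{\overset{#1}{\longleftrightarrow}}
\DeclareMathOperator{\prob}{\mathbb P}
\DeclareMathOperator{\mean}{\mathbb E}
\DeclareMathOperator{\Cov}{Cov}
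\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharpness and QFCLT for level sets of correlated fields]{Sharp phase transition and quenched invariance principles for level sets of gradient interfaces and strongly correlated Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random fields on $\Z^d$ that are monotone functions of a white noise and whose dependence on distant noise decays like an arbitrarily small power. Examples are the Ginzburg--Landau interface with uniformly convex potential in $d\ge3$, the membrane model in $d\ge5$ and fractional Gaussian free fields. We prove that the percolation transition of their level sets is sharp on both sides. Above the critical level, connection probabilities decay at a stretched exponential rate. Below it there is percolation in a slab and, under a finite energy condition satisfied by all these examples, large clusters are locally unique. As a consequence, the random conductance model on the infinite cluster satisfies a quenched invariance principle at every supercritical level. The main tool is a localisation inequality for rare events in Gaussian space.
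\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The model}
Let $d\ge2$. We write $|x|$ for the maximum norm of $x\in\Z^d$ and measure diameters in this norm. Set $B(x,r)=\{y:|y-x|\le r\}$, $B(r)=B(0,r)$ and $\partial B(r)=\{y:|y|=r\}$. Let $W=(W_z)_{z\in\Z^d}$ be independent white noises on $\R$, and let $(\tau_xW)_z=W_{x+z}$. For $g\in L^2(\Z^d\times\R)$ we denote by $W+g$ the Cameron--Martin shift of $W$. We study stationary fields
\[
 \phi_x=F(\tau_xW),\qquad x\in\Z^d,
\]
where $F$ is real valued and square integrable.

\begin{assumption}\label{ass:field}
There are $\alpha>0$ and $C_0<\infty$ such that the following holds.
\begin{enumerate}[(i)]
\item If $g\ge0$, then $F(W+g)\ge F(W)$ a.s.
\item If $r\ge0$ and $g(z,\cdot)=0$ for all $|z|<r$, then
\begin{equation}\label{eq:local}
 |F(W+g)-F(W)|\le C_0(1+r)^{-\alpha}\|g\|_{L^2}\qquad\text{a.s.}
\end{equation}
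\item The law of $\phi$ is invariant under permutations and reflections of the coordinates of $\Z^d$.
\end{enumerate}
\end{assumption}

\begin{assumption}[finite energy]\label{ass:energy}
There is a field $\psi_x=F'(\tau_xW)$, with $F'$ square integrable and satisfying \eqref{eq:local}, such that the conditional law of $\phi_0$ given $\psi$ and $(\phi_y)_{y\ne0}$ has a density. For every $M$ there is $c_M>0$ such that this density is at least $c_M$ on $[-M,M]$ whenever $|\psi_0|\le M$ and $|\phi_y|\le M$ for all neighbours $y$ of $0$.
\end{assumption}

\begin{remark}
The field need be neither Gaussian nor Markov. As $\alpha$ can be arbitrarily small, its covariance need not be summable.
\end{remark}

We regard the level set $\{\phi\ge h\}$ as a subgraph of the nearest neighbour lattice. The notation ``$A\lr{h}A'$ in $D$'' means that a path in $\{\phi\ge h\}\cap D$ joins $A$ to $A'$; we omit $D$ when $D=\Z^d$. The critical level is
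\[
 h_*=\sup\big\{h:\prob[0\lr{h}\infty]>0\big\}.
\]
By \emph{conductances on $\{\phi\ge h\}$} we mean a stationary ergodic field $\omega$ of non-negative edge weights, defined jointly with $\phi$, such that $\omega(\{x,y\})>0$ exactly when $\phi_x\wedge\phi_y\ge h$. The associated random walk $X$ has generator
\[
 \mathcal L^\omega f(x)=\sum_{y\sim x}\omega(\{x,y\})\big(f(y)-f(x)\big).
\]

\subsection{Main result}
We want to describe the level sets, and the walk on them, at every level $h\ne h_*$.

\begin{definition}
(i) \emph{Local uniqueness} holds at level $h$ if for every $\eta\in(0,\frac12]$ there are $c,C>0$ such that, for all $N\ge1$, the following has probability at least $1-Ce^{-N^c}$. Some cluster of $\{\phi\ge h\}$ of diameter at least $N$ meets $B(N)$, and all sites of $B(N)$ whose clusters have diameter at least $\eta N$ are connected to each other in $\{\phi\ge h\}\cap B(2N)$.

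(ii) The \emph{quenched functional CLT} (QFCLT) holds if, for almost every $\omega$ in which $0$ belongs to an infinite cluster, the process $(n^{-1}X_{n^2t})_{t\ge0}$ started at $0$ converges in law in Skorohod space to a Brownian motion with a deterministic, non-degenerate covariance matrix.
\end{definition}

\begin{theorem}[Sharpness]\label{thm:sharp}
Suppose that Assumption~\ref{ass:field} holds. Then $h_*$ is finite, and:
\begin{enumerate}[(i)]
\item For $h>h_*$ there are $c,C>0$ with $\prob[0\lr{h}\partial B(N)]\le Ce^{-N^c}$ for all $N$.
\item For $h<h_*$ there is $L$ such that $\{\phi\ge h\}\cap(\Z^2\times[-L,L]^{d-2})$ a.s.\ contains an infinite cluster.
\item If Assumption~\ref{ass:energy} also holds, then local uniqueness holds at every level $h<h_*$. In particular the infinite cluster is unique, and the probability that $0$ lies in a finite cluster reaching $\partial B(N)$ is at most $Ce^{-N^c}$.
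\end{enumerate}
\end{theorem}

\begin{theorem}[Quenched invariance principle]\label{thm:QIP}
Suppose that Assumptions~\ref{ass:field} and \ref{ass:energy} hold, and let $h<h_*$. Let $\omega$ be conductances on $\{\phi\ge h\}$ such that, for every edge $e$,
\[
 \mean[\omega(e)^p]<\infty\quad\text{and}\quad\mean[\omega(e)^{-q}\,\one_{\omega(e)>0}]<\infty,
\]
where $p,q\ge1$ and $1/p+1/q<2/d$. Then the QFCLT holds.
\end{theorem}

\begin{remark}
We obtain Theorem~\ref{thm:QIP} by verifying the axioms of \cite{DRS14} throughout the supercritical phase. Hence the bounds on chemical distances in \cite{DRS14}, and the Gaussian heat kernel bounds and Harnack inequalities for the simple random walk in \cite{Sa17}, also hold for every $h<h_*$.
\end{remark}

\begin{remark}
We prove nothing at $h=h_*$, and the exponents $c$ are not optimal. Monotonicity is used in an essential way in Lemma~\ref{lem:sprinkle}.
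\end{remark}

On the supercritical Bernoulli cluster the QFCLT is due to Sidoravicius and Sznitman \cite{SS04}, Berger and Biskup \cite{BB07}, and Mathieu and Piatnitski \cite{MP07}. It holds down to the critical point because the theorem of Grimmett and Marstrand \cite{GM90} provides local uniqueness. For models with long-range correlations, Drewitz, R\'ath and Sapozhnikov \cite{DRS14} introduced a set of axioms under which the QFCLT was proved by Procaccia, Rosenthal and Sapozhnikov \cite{PRS16}. Deuschel, Nguyen and Slowik \cite{DNS18} allowed degenerate ergodic weights on any cluster whose large balls are regular, and this regularity follows from the axioms by \cite{Sa17}. One of the axioms is local uniqueness. It is usually easy far from criticality and difficult otherwise, which is why Example~1.13 of \cite{DNS18} treats the Gaussian free field only in a restricted range of levels.

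Level set percolation for the free field goes back to \cite{BLM87,RS13}. For this field Theorem~\ref{thm:sharp} is the theorem of Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS23}; the vacant set of random interlacements is treated in \cite{DGRST23}. Severo \cite{Se22} proved sharpness for smooth Gaussian fields with integrable correlations. Muirhead \cite{Mu24} proved the subcritical statement (i) for a large class of strongly correlated Gaussian fields, including the membrane model and without assuming positive correlations. On the supercritical side, local uniqueness for the membrane model was obtained in a perturbative range by Chiarini and Nitzschner \cite{CN23}. For Ginzburg--Landau fields, Rodriguez \cite{Ro16} established decoupling inequalities and a non-trivial phase transition. For independent percolation, supercritical sharpness is now known on all transitive graphs \cite{CMT24,DERST26}.

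To our knowledge, all three parts of Theorem~\ref{thm:sharp} are new for non-Gaussian Ginzburg--Landau fields. Parts (ii) and (iii) are new for the membrane model and for general Gaussian fields with non-summable covariance. The proof does not use the Grimmett--Marstrand theorem or any other sharpness result.
\medskip

The assumptions are checked for the following examples in Appendix~\ref{app}.

\begin{example}[Ginzburg--Landau interfaces]\label{ex:GL}
Let $d\ge3$, and let $V\in C^2(\R)$ be even with $0<c_-\le V''\le c_+<\infty$. Let $\phi$ be the ergodic, centred, square integrable Gibbs field with formal Hamiltonian $\sum_{\{x,y\}}V(\phi_x-\phi_y)$; see \cite{FS97,Fu05}. Both assumptions hold, with $\alpha=(d-2)/4$. Since $\phi_0$ has Gaussian tails, Theorem~\ref{thm:QIP} applies for instance to
\[
 \omega(\{x,y\})=e^{\phi_x+\phi_y}\,\one_{\phi_x\wedge\phi_y\ge h},\qquad h<h_*.
\]
\end{example}

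\begin{example}[Membrane model and fractional fields]\label{ex:frac}
Let $P$ be the transition matrix of the simple random walk and let $0<s<d/2$. The centred Gaussian field with covariance $(I-P)^{-s}$ satisfies both assumptions. The free field is the case $s=1$, and the membrane model is the case $s=2$.
\end{example}

\begin{example}[Moving averages]\label{ex:MA}
Let $Z,Z'$ be independent i.i.d.\ standard Gaussian fields. Let $k$ have the symmetries of the lattice, with $0\le k(z)\le C(1+|z|)^{-d/2-\alpha}$. Then $\phi=\sigma Z+k*Z'$ satisfies Assumption~\ref{ass:field} for $\sigma\ge0$, and Assumption~\ref{ass:energy} for $\sigma>0$.
\end{example}

\subsection{The method}
As in \cite{RS13}, we introduce
\[
 h_{**}=\inf\Big\{h:\ \liminf_{n\to\infty}\prob\big[B(n)\lr{h}\partial B(2n)\big]=0\Big\}\ \ge\ h_*.
\]
Above $h_{**}$, a standard renormalisation gives fast decay. Below $h_{**}$, two points at distance $n$ are connected inside a box of comparable size with probability at least $n^{-C}$. The task is to turn this into a probability close to one by lowering the level slightly. Classical sharp threshold theorems cannot do so, because the exponent $C$ is large.

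Proposition~\ref{prop:loc} closes this gap. It says that an event of probability $e^{-\lambda}$, once suitably smoothed, acquires probability $\exp(-\lambda^{1-c})$ if the noise may be modified on a \emph{deterministic} set $J$ of size $\exp(\lambda^{1-c})$. A path in the modified field consists of a few pieces of the original level set with endpoints near $J$. So some fixed pair of distant points is connected with probability $\exp(-\lambda^{1-c'})$, and the argument can be repeated.

The localisation inequality is in the spirit of a conjecture of Kahn and Kalai \cite{KK07} on increasing events with nearly minimal boundary; see also \cite{KLLM24}. We prove it by running the hypercontractive argument of Friedgut's junta theorem \cite{Fr98} relative to an extremal function. The use of extremal functions is familiar from logarithmic Sobolev inequalities \cite{Rot81}.

After finitely many repetitions the probability is large enough for superconcentration \cite{Ch14} to apply. As in \cite{MRV23} we apply it to a threshold level, and we make influences small by the averaging trick of \cite{BKS03}. The resulting connections are glued by a uniqueness estimate that combines counting of boundary clusters with sprinkling, in the manner of \cite{Ce15,BT17}. Combining sharp thresholds with such a uniqueness zone is also the strategy of \cite{DKT21,CMT24}. A renormalisation finishes the proof.
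\medskip

Section~\ref{sec:proof} contains the proofs of both theorems. The localisation inequality, which does not involve percolation, is proved in Section~\ref{sec:loc}, where the standard Gaussian inequalities that we use are also listed. The appendix deals with the examples.

Constants $c,C$ may change from line to line. They may depend on the field, on fixed levels and on $\ve$, but not on $n$ or $R$. Euclidean norms of noise vectors are written $|\cdot|_2$.

\section{Sharpness and quenched invariance principle}\label{sec:proof}
Assumption~\ref{ass:field} is in force in the whole section.

\subsection{Finite range approximation and sprinkling}
\begin{lemma}\label{lem:approx}
For every integer $R\ge1$ there are i.i.d.\ finite-dimensional standard Gaussian vectors $w_z$, with $w_z$ a function of $W_z$, and a non-decreasing Lipschitz function $F_R$ such that the stationary field $\phi^R_x=F_R((w_{x+z})_{z\in B(R)})$ satisfies
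\begin{align}
 &\prob\big[|\phi_0-\phi^R_0|>R^{-\alpha/2}\big]\le Ce^{-cR^\alpha},\label{eq:approx}\\
 &\sum_{|z-x|\ge r}|\nabla_z\phi^R_x|_2^2\le C_0^2(1+r)^{-2\alpha}\quad\text{a.e., for all }r\ge0.\label{eq:grad}
\end{align}
Here $\nabla_z$ is the gradient in $w_z$. Apart from monotonicity, the same holds for $\psi$.
\end{lemma}
\begin{proof}
Let $w_z$ consist of the normalised integrals of $W_z$ over the dyadic intervals of length $2^{-j}$ in $[-j,j]$. Let $F_{R,j}$ be the conditional expectation of $F$ given $(w_z)_{z\in B(R)}$. Conditional expectation commutes with shifts of these coordinates. Hence $F_{R,j}$ has a non-decreasing Lipschitz version that satisfies \eqref{eq:grad}.

Let $R'>R$. Given $(w_z)_{z\in B(R)}$, the difference $F_{R',j}-F_{R,j}$ is centred and $C_0R^{-\alpha}$-Lipschitz. By \eqref{eq:conc}, its modulus exceeds $\frac12R^{-\alpha/2}$ with probability at most $2e^{-cR^\alpha}$. Since $F_{R',j}\to F$ in $L^2$ as $R',j\to\infty$, we can take $F_R=F_{R,j}$ with $j$ large.
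\end{proof}

We note three consequences. First, $\phi$ is positively associated, because by Harris' inequality it is a limit of positively associated fields. Second, every site is at distance at least $|x-y|/2$ from $x$ or from $y$, so \eqref{eq:grad} gives
\begin{equation}\label{eq:gram}
 |\langle\nabla\phi^R_x,\nabla\phi^R_y\rangle|\le C(1+|x-y|)^{-\alpha}.
\end{equation}
Third, for $k\ge1$ and any shift $g$ of the noise with $|g|_2\le k$,
\begin{equation}\label{eq:sparse}
 \#\big\{x:|\phi^R_x(w+g)-\phi^R_x(w)|>\ve\big\}\le Ck^{2+d/\alpha}.
\end{equation}
Indeed, take $\ell=\lceil(2C_0k/\ve)^{1/\alpha}\rceil$. The part of $g$ outside $B(x,\ell)$ changes $\phi_x^R$ by at most $\ve/2$. So each $x$ counted in \eqref{eq:sparse} satisfies $\sum_{z\in B(x,\ell)}|g_z|_2^2\ge(\ve/2C_0)^2$, and it remains to sum over $x$.

\begin{lemma}\label{lem:poly}
Let $h<h_{**}$. Then $\prob[x\lr{h}y\text{ in }B(2k)]\ge ck^{-C}$ for all $k\ge1$ and $x,y\in B(k)$.
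\end{lemma}
\begin{proof}
By the definition of $h_{**}$ and a union bound, $\prob[0\lr{h}\partial B(j)]\ge cj^{-d}$ for all $j\ge1$. By symmetry there is $z$ with $z_1=j$ and $\prob[0\lr{h}z\text{ in }B(j)]\ge cj^{-2d}$. Reflect in the hyperplane $\{x_1=j\}$. By positive association, $0$ and $2je_1$ are connected in $B(j)\cup B(2je_1,j)$ with probability at least $cj^{-4d}$. We can go from $x$ to $y$ inside $B(k)$ by at most $d$ such moves, with $j\le k$, and at most $d$ unit steps. Positive association gives the claim.
\end{proof}

Let $\xi_\delta$ denote a Bernoulli site percolation of density $\delta$, independent of $W$. The next lemma trades it for a change of level. Comparisons of this kind also appear in \cite{DGRS23}.

\begin{lemma}[sprinkling]\label{lem:sprinkle}
Let $h_1<h_{**}$. There is $c_1>0$ such that, for all large $R$, all $h\le h_1$, $\ve\in(0,1)$ and $\delta\le c_1\ve R^{-d}$, and every increasing event $\mathcal E$ depending on finitely many sites,
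\[
 \prob\big[\{\phi^R\ge h\}\cup\xi_\delta\in\mathcal E\big]\le\prob\big[\{\phi^R\ge h-\ve\}\in\mathcal E\big].
\]
\end{lemma}
\begin{proof}
Write $\vp=\phi^R$ and $\chi(s)=(s-h_1)_+\wedge1$. Since $h_1<h_{**}$, we have $\prob[\phi_0>h_1]>0$. Thus $\mean\chi(\vp_0)\ge c$ for large $R$.

Let $(Y_x)$ be i.i.d., independent of everything else, with a smooth density supported in $[0,\ve/2]$. Put $\eta=\{\vp+Y\ge h\}\cup\xi_\delta$ and
\[
 f(\vp)=\prob[\eta\in\mathcal E\mid\vp],\qquad\Psi(h,\delta)=\mean f(\vp).
\]
The function $f$ is smooth and non-decreasing, and $-\partial_h\Psi=\mean\sum_y\partial_yf$.

Let $\mathcal P_x=\{\eta\notin\mathcal E,\ \eta\cup\{x\}\in\mathcal E\}$. Russo's formula reads $(1-\delta)\partial_\delta\Psi=\sum_x\prob[\mathcal P_x]$. We have $\one_{\eta\in\mathcal E}=\one_{\eta\cup\{x\}\in\mathcal E}-\one_{\mathcal P_x}$. The first term on the right is positively correlated with $\chi(\vp_x)$ by Harris' inequality, and $\chi(\vp_x)=0$ on $\mathcal P_x$. Therefore
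\[
 \Cov\big(f(\vp),\chi(\vp_x)\big)\ge\prob[\mathcal P_x]\,\mean\chi(\vp_x)\ge c\prob[\mathcal P_x].
\]
On the other hand, by \eqref{eq:cov} this covariance equals
\[
 \sum_y\int_0^\infty e^{-s}\mean\big[\partial_yf\,\langle\nabla\vp_y,T_s\nabla\chi(\vp_x)\rangle\big]\,\md s .
\]
The scalar product is at most $C_0^2$ and vanishes unless $|x-y|\le2R$. Summing over $x$, we get $\partial_\delta\Psi\le-CR^d\partial_h\Psi$ for $\delta\le\frac12$ and $h\le h_1$.

Hence, for small $c_1$, the map $s\mapsto\Psi(h-s\ve/2,(1-s)\delta)$ is non-decreasing on $[0,1]$. Its value at $0$ is at least the left-hand side of the claim, and its value at $1$ is at most the right-hand side.
\end{proof}

\subsection{Connections over large distances}
In this subsection and the next, $n$ is a large integer, $\ve\in(0,1)$ is fixed, and
\begin{gather*}
 \beta=\frac{\alpha}{d+\alpha},\qquad\zeta=\frac{\alpha}{8\alpha+2d},\\
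 R=\lceil(\log n)^{4/\alpha}\rceil,\qquad\rho=\lfloor e^{(\log n)^\zeta}\rfloor,\qquad r=\lfloor\sqrt n\rfloor,\qquad\vp=\phi^R .
\end{gather*}
By \eqref{eq:approx}, for large $n$,
\begin{equation}\label{eq:transfer}
 \prob\big[\max\nolimits_{B(8n)}|\phi-\vp|>\ve\big]\le e^{-(\log n)^3}.
\end{equation}

\begin{prop}[improving the exponent]\label{prop:improve}
Let $h<h_{**}$. There is $C$ such that the following holds for large $n$. Let $a,b\in B(n)$ with $|a-b|\ge\sqrt n$, let $(\log n)^{\zeta/4}\le\lambda\le(\log n)^2$, and suppose that
\[
 \prob\big[a\lr{h}b\text{ in }B(n)\big]\ge e^{-\lambda}.
\]
Then there are $a',b'\in B(n)$ with $|a'-b'|\ge|a-b|/(\log n)^C$ and
\[
 \prob\big[a'\lr{h-7\ve}b'\text{ in }B(n)\big]\ge\exp\big(-\lambda^{1-\beta/10}\big).
\]
\end{prop}
\begin{proof}
All connections in this proof are inside $B(n)$. Let $h_0=h-\ve$, and let $A$ be the event that $a$ and $b$ are connected in $\{\vp\ge h_0\}$. By \eqref{eq:transfer}, $\prob[A]\ge e^{-2\lambda}$. Let $\delta=c_1\ve R^{-d}$ with $c_1$ from Lemma~\ref{lem:sprinkle} for $h_1=h$, and set
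\[
 L_0=\ve^{-1}\log(1/\delta)\le C\log\log n,\qquad\Theta=\lambda/\ve .
\]

\emph{Step 1: smoothing the event.} For $f\in\R^{B(n)}$, open the sites $x$ independently with probabilities $\delta^{\min\{1,(h_0-f_x)_+/\ve\}}$. Let $U(f)$ be the logarithm of the probability that $a$ and $b$ are connected. Then $U$ is bounded, non-positive and non-decreasing, and $U(\vp)=0$ on $A$. The connection probability is affine in each site parameter, with non-negative coefficients. So raising $f_x$ by $s$ raises $U$ by at most $L_0s$. Put
\[
 U_1(f)=\sup_{s\ge0}\big(U(f+s\one)-\Theta s\big).
\]
This function has the same properties, and in addition $U_1(f+s\one)\le U_1(f)+\Theta s$ for $s\ge0$. Let $U_2(f)$ be the average of $U_1(f+y)$ with respect to a smooth density supported in $[0,\ve]^{B(n)}$. Then $U_2$ is smooth, bounded and non-positive, $U_2(\vp)=0$ on $A$, and
\begin{equation}\label{eq:U}
 0\le\partial_xU_2\le L_0,\qquad\sum_x\partial_xU_2\le\Theta .
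\end{equation}
Moreover $U_2(f)\le U_1(f+\ve\one)\le\max\{U(f+2\ve\one),-\Theta\ve\}$. Hence
\begin{equation}\label{eq:meaning}
 e^{U_2(f)}\le\prob\big[a,b\text{ are connected in }\{f\ge h_0-3\ve\}\cup\xi_\delta\big]+e^{-\lambda}.
\end{equation}

\emph{Step 2: localisation.} Let $H(w)=U_2(\vp(w))$, a function of $(w_z)_{z\in B(n+R)}$. By \eqref{eq:gram} and \eqref{eq:U}, for every $\ell\ge1$,
\[
 |\nabla H|_2^2\le C\sum_{x,y}\frac{\partial_xU_2\,\partial_yU_2}{(1+|x-y|)^{\alpha}}\le C\Theta\big(L_0\ell^d+\Theta\ell^{-\alpha}\big).
\]
With $\ell=\Theta^{1/(d+\alpha)}$ we get, for large $n$,
\[
 |\nabla H|_2^2\le CL_0\Theta^{2-\beta}\le\lambda^{2-3\beta/4}=:K^2 .
\]
This gain over the trivial bound $C\lambda^2$ is what makes the argument work. We also have $\sum_z|\nabla_zH|_2\le C\Theta R^d\le(\log n)^C=:M$.

Apply Proposition~\ref{prop:loc} with $2\lambda$ in place of $\lambda$, $\theta=\lambda^{\beta/8}$ and $t=\lambda^{-1+\beta/4}$. Then $\lambda_0\le4\lambda^{1-\beta/8}$. We obtain a deterministic set $J$ with
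\[
 \log|J|\le C\lambda^{1-\beta/4}\log\log n\le\lambda^{1-\beta/8},
\]
and a random shift $g$, supported on $J$, such that $|g|_2\le(\log n)^C$ and
\[
 \mean e^{H(w+g)}\ge\exp(-C\lambda^{1-\beta/8}).
\]

\emph{Step 3: extracting a pair.} Let $S$ be the set of sites of $B(n)$ at which $\vp(w+g)$ exceeds $\vp(w)+\ve$. Then $S\subset J+B(R)$, and $|S|\le(\log n)^C$ by \eqref{eq:sparse}. Let $\eta=\{\vp(w)\ge h_0-4\ve\}\cup\xi_\delta$. By \eqref{eq:meaning}, with probability at least $\exp(-C\lambda^{1-\beta/8})$ there is a self-avoiding path from $a$ to $b$ in $\eta\cup S$.

Deleting $S$ from this path leaves at most $|S|+1$ paths in $\eta$. Their endpoints belong to the deterministic set $J^+=\{a,b\}\cup(J+B(R+1))$. One of them has endpoints at distance at least
\[
 \frac{|a-b|-2|S|}{|S|+1}\ge\frac{|a-b|}{(\log n)^C}.
\]
By a union bound over pairs in $J^+$, some fixed $a',b'\in B(n)$ at such a distance are connected in $\eta$ with probability at least $\exp(-C\lambda^{1-\beta/8})$. Lemma~\ref{lem:sprinkle} removes $\xi_\delta$, and \eqref{eq:transfer} replaces $\vp$ by $\phi$. Each of these two steps lowers the level by $\ve$.
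\end{proof}

\begin{prop}[connecting distant boxes]\label{prop:connect}
Let $h<h_{**}$. There is $C$ such that for every large $n$ there is an integer $m\in[n/(\log n)^C,4n]$ with
\[
 \prob\big[B(2\rho)\lr{h}B(me_1,2\rho)\text{ in }B(8n)\big]\ge1-\exp\big(-(\log n)^{\zeta/3}\big).
\]
\end{prop}
\begin{proof}
Choose $k_0$ with $2(1-\beta/10)^{k_0}\le\zeta/4$, and $\ve$ with $h+(7k_0+6)\ve<h_{**}$. By Lemma~\ref{lem:poly}, the hypothesis of Proposition~\ref{prop:improve} holds at level $h+(7k_0+6)\ve$ for $a=0$, $b=\lfloor n/2\rfloor e_1$ and $\lambda=(\log n)^2$. We apply that proposition at most $k_0$ times. This gives $a,b\in B(n)$ with $|a-b|\ge n/(\log n)^C$ that are connected in $B(n)$ at level $h+6\ve$ with probability at least $e^{-\lambda}$, where now $\lambda=(\log n)^{\zeta/4}$.

By symmetry we may assume $b_1-a_1=|a-b|$. Let $m=2|a-b|$ and $v=me_1$. Translate by $-a$, reflect in $\{x_1=m/2\}$, and use positive association and \eqref{eq:transfer}. It follows that
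\begin{equation}\label{eq:sub}
 \prob\big[0,v\text{ are connected in }\{\vp\ge h+5\ve\}\cap B(6n)\big]\ge e^{-3\lambda}.
\end{equation}

Let $\sigma_0(f)$ be the largest $s$ such that $B(\rho)$ and $B(v,\rho)$ are connected in $\{f\ge s\}\cap B(7n)$. Let $\sigma_1$ be obtained from $\sigma_0$ by smoothing as in Step~1 above. Then $\sigma_0\le\sigma_1\le\sigma_0+\ve$, and the partial derivatives of $\sigma_1$ are non-negative with sum one. Define
\[
 \sigma=\frac1{|B(\rho)|}\sum_{z\in B(\rho)}\sigma_1(\vp_{z+\cdot}).
\]
The derivatives $\partial_x\sigma$ with respect to $\vp_x$ are again non-negative with sum one. By stationarity, $\mean\partial_x\sigma\le1/|B(\rho)|$. On the event in \eqref{eq:sub} we have $\sigma\ge h+5\ve$. If $\sigma>h+2\ve$, then $B(2\rho)$ and $B(v,2\rho)$ are connected in $\{\vp\ge h+\ve\}\cap B(8n)$. In view of \eqref{eq:transfer}, it remains to bound $\prob[\sigma\le h+2\ve]$.

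Let $f_1,f_2$ be smooth $[0,1]$-valued functions of $\sigma$ with derivatives bounded by $2/\ve$, such that
\[
 \one_{\sigma\ge h+5\ve}\le f_1\le\one_{\sigma\ge h+4\ve},\qquad\one_{\sigma\le h+2\ve}\le f_2\le\one_{\sigma\le h+3\ve}.
\]
Put $t=(\log n)^{-\zeta/2}$. Two Gaussian vectors with correlation $e^{-t}$ can be written as $w^\pm=a_tw'\pm b_tw''$, where $w',w''$ are independent standard Gaussian and $b_t^2\le t/2$. Given $w'$, the difference $\sigma(w^+)-\sigma(w^-)$ is an odd, $2C_0b_t$-Lipschitz function of $w''$. So \eqref{eq:conc} gives
\[
 \mean[f_1T_tf_2]\le\prob[\sigma(w^+)-\sigma(w^-)\ge\ve]\le e^{-c/t}.
\]

Next, $|\nabla_zf_i|_2\le Cm_z$, where $m_z=\sum_{x\in B(z,R)}\partial_x\sigma\le1$. We have $\mean m_z\le1/\rho$ and $\sum_z\mean m_z=|B(R)|$. Let $p=1+e^{-t}$, so that $2/p-1\ge t/3$. By \eqref{eq:cov} and \eqref{eq:hyper},
\[
 |\Cov(f_1,T_tf_2)|\le C\sum_z\|m_z\|_p^2\le C\sum_z(\mean m_z)^{2/p}\le CR^d\rho^{-t/3}.
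\]
Together these bounds give $\mean f_1\,\mean f_2\le\exp(-c(\log n)^{\zeta/2})$. Since $\mean f_1\ge e^{-3\lambda}$, the claim follows.
\end{proof}

\subsection{Uniqueness of long clusters near a point}
For $h'<h$, let $\mathcal U(h,h')$ be the event that all sites of $B(2\rho)$ that are connected to $\partial B(r)$ in $\{\phi\ge h\}$ are connected to each other in $\{\phi\ge h'\}\cap B(r)$.

\begin{prop}\label{prop:unique}
If $h'<h<h_{**}$, then $\prob[\mathcal U(h,h')]\ge1-1/\rho$ for large $n$.
\end{prop}
\begin{proof}
Take $\ve\le(h-h')/3$ with $h+2\ve<h_{**}$, and set $\ve'=\rho^{-2d-2}$. Fix $x,y\in B(2\rho)$ and a level $s\le h$, and let $\eta=\{\vp\ge s\}$. Let $\mathcal D_{xy}$ be the event that $x$ and $y$ are both connected to $\partial B(r)$. Let $\mathcal E_{xy}\subset\mathcal D_{xy}$ be the event that, in addition, they are connected to each other in $B(r)$. Both events are increasing.

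\emph{Step 1: few sites are missing.} By Lemma~\ref{lem:poly} and \eqref{eq:transfer}, the sites $x$ and $y$ are connected in $\{\vp\ge h+\ve\}\cap B(4\rho)$ with probability at least $\rho^{-C}$. By \eqref{eq:conc}, with probability at least $1-\ve'$ this connection can be created by a shift of the noise of norm at most $C\sqrt{\log\rho}$. Let $\mathcal N$ be the event that adding at most
\[
 k=C(\log\rho)^{1+d/(2\alpha)}
\]
sites to $\eta$ connects $x$ and $y$ inside $B(4\rho)$. By \eqref{eq:sparse}, $\prob[\mathcal N]\ge1-\ve'$ if $C$ is large.

\emph{Step 2: merging.} Let $\delta=c_1\ve'R^{-d}$ with $c_1$ from Lemma~\ref{lem:sprinkle} for $h_1=h$, and let $\delta'=\delta/|B(4\rho)|$. Put
\[
 G_0=\mathcal N\cap\{\eta\in\mathcal D_{xy}\}\cap\{\eta\cup\xi_\delta\notin\mathcal E_{xy}\},
\]
and let $G_z$ be its translate by $z$. Let $\ell=\lfloor r/2\rfloor$. For $z\in B(\ell/2)$, let $\xi^z$ be independent Bernoulli percolations of density $\delta'$ on $B(z,4\rho)$. We may couple them so that $\bigcup_z\xi^z\subset\xi_\delta$. Add the sets $\xi^z$ to $\eta\cap B(\ell)$ one after another.

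Let $G_z'$ be the event that the translate of $\mathcal N$ by $z$ occurs and that, just before $\xi^z$ is added, $x+z$ and $y+z$ lie in distinct clusters that both meet $\partial B(\ell)$. Then $G_z\subset G_z'$, because $B(\ell)\subset B(z,r)$. Also $G_z'$ is independent of $\xi^z$. Given $G'_z$, adding $\xi^z$ merges the two clusters with probability at least $(\delta')^k$.

The number of clusters meeting $\partial B(\ell)$ starts at no more than $|\partial B(\ell)|$ and never increases. So $(\delta')^k\sum_z\prob[G_z]\le|\partial B(\ell)|$. By the choice of $\zeta$,
\[
 k\log(1/\delta')\le C(\log\rho)^{2+d/(2\alpha)}\le C(\log n)^{1/4}.
\]
By stationarity, $\prob[G_0]\le n^{-1/3}\le\ve'$.

\emph{Step 3: removing the sprinkling.} Write $\prob_s$ for the law of $\{\vp\ge s\}$. The first two steps and Lemma~\ref{lem:sprinkle} give $\prob_{s-\ve'}[\mathcal E_{xy}]\ge\prob_s[\mathcal D_{xy}]-2\ve'$. Thus
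\[
 \prob_{s-\ve'}[\mathcal D_{xy}\setminus\mathcal E_{xy}]\le\prob_{s-\ve'}[\mathcal D_{xy}]-\prob_s[\mathcal D_{xy}]+2\ve'.
\]
Sum over $x,y$ and over $s=h-\ve-j\ve'$, $0\le j<\lfloor\ve/\ve'\rfloor$. The differences telescope. Hence there is $s^*\in[h-2\ve,h-\ve]$ with
\[
 \sum_{x,y}\prob_{s^*}[\mathcal D_{xy}\setminus\mathcal E_{xy}]\le C\rho^{2d}\ve'=C\rho^{-2}.
\]
If $\mathcal U(h,h')$ fails and $|\phi-\vp|\le\ve$ on $B(r)$, then $\{\vp\ge s^*\}$ belongs to $\mathcal D_{xy}\setminus\mathcal E_{xy}$ for some $x,y$. We conclude with \eqref{eq:transfer}.
\end{proof}

\subsection{Renormalisation}
Let $\Phi=(\phi,\psi)$, where $\psi=0$ if Assumption~\ref{ass:energy} is not imposed. Given $L$, we call the points of $L\Z^d$ \emph{coarse}. Two coarse points are $*$-adjacent if their distance in the maximum norm is $L$. The next lemma is a renormalisation of the type used in \cite{RS13,DRS14}.

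\begin{lemma}\label{lem:renorm}
For every $\ve>0$ there are $L_1$ and $c_2>0$ with the following property. Let $L\ge L_1$, and let $E$ be a Borel set of configurations on $B(10L)$ with
\[
 \prob[\dist_\infty(\Phi,E)\le\ve]\le c_2,
\]
where $\dist_\infty$ refers to the maximum norm. Call a coarse point $x$ \emph{bad} if $\Phi_{x+\cdot}\in E$. Then there are $c,C>0$ such that, for all $N$, the bad $*$-cluster of $0$ has diameter at least $N$ with probability at most $Ce^{-N^c}$.
\end{lemma}
\begin{proof}
Let $L^{(k)}=100^kL$ and $\ve_k=\ve/(k+1)$. Let $E_k$ be the set of configurations with a bad $*$-path from $B(L^{(k)})$ to the complement of $B(2L^{(k)})$. It depends only on $B(13L^{(k)})$. Set $p_k=\prob[\dist_\infty(\Phi,E_k)\le\ve_k]$. Then $p_0\le3^dc_2$.

The set $E_{k+1}$ is covered by a bounded number of intersections of two translates of $E_k$, by points of $L^{(k)}\Z^d$ at distance at least $50L^{(k)}$ from each other. Approximate $\Phi$ by Lemma~\ref{lem:approx} with range $L^{(k)}$. The approximations in the two relevant boxes are independent. For large $L_1$, their error exceeds $(\ve_k-\ve_{k+1})/2$ somewhere in such a box with probability at most $e_k=\exp(-(L^{(k)})^{\alpha/2})$. Hence
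\[
 p_{k+1}\le C_d(p_k^2+e_k),
\]
where $C_d$ depends only on $d$.

Let $\kappa=\min\{2,100^{\alpha/2}\}>1$. For large $L_1$ we have $C_d^2e_k\le\frac14e^{-\kappa^{k+1}}$ for all $k$. If $c_2$ is small, induction gives $C_dp_k\le\frac12e^{-\kappa^k}$. This implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Finiteness.} Apply Lemma~\ref{lem:renorm} with $\ve=1$, $L=L_1$ and $E=\{\max_{B(L)}\phi\ge h\}$. For large $h$ its hypothesis holds, so $h_{**}<\infty$. With $E=\{\min_{B(L)}\phi<h\}$ and $h$ very negative, a Peierls argument in a coarse plane gives $h_*>-\infty$.

\emph{Levels above $h_{**}$.} Let $h-\ve>h_{**}$ and $E=\{B(L)\lr{h}\partial B(2L)\}$. By the definition of $h_{**}$, the hypothesis of Lemma~\ref{lem:renorm} holds for some $L\ge L_1$. A long path in $\{\phi\ge h\}$ induces a bad $*$-path of comparable diameter. So the bound in (i) holds for $h>h_{**}$.

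\emph{Good points.} Let $h<h_2<h_1<h_{**}$. Choose $\ve$ with $h_1+\ve<h_{**}$ and $h_2+\ve<h_1-\ve$. For large $n$, take $m$ from Proposition~\ref{prop:connect} at level $h_1+\ve$, and let $L=m\lceil n/m\rceil\in[n,5n]$. Let $M>|h|+|h_1|$. We call a coarse point $x$ \emph{good} if:
\begin{enumerate}[(a)]
\item $B(u,2\rho)\lr{h_1}B(u',2\rho)$ in $B(u,8n)$, for all neighbouring points $u,u'$ of the lattice $m\Z^d$ in $B(x,L)$;
\item the translate of $\mathcal U(h_1,h_2)$ by $u$ occurs, for all $u\in m\Z^d\cap B(x,L)$;
\item $|\phi|\le M$ and $|\psi|\le M$ on $B(x,L+1)$.
\end{enumerate}
Suppose that (a) holds at level $h_1+\ve$, that (b) holds with the levels $(h_1-\ve,h_2+\ve)$, and that (c) holds with $M-2\ve$. These levels can be moved slightly further in the same directions, keeping the stated strict inequalities, and we do so when invoking the two propositions. Then $\Phi$ is at distance more than $\ve$ from every configuration in which $x$ is not good.

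There are at most $(\log n)^C$ points $u$ in (a) and (b). By Propositions~\ref{prop:connect} and \ref{prop:unique} and symmetry, we can therefore fix first $n$ and then $M$ so large that Lemma~\ref{lem:renorm} applies to the points that are not good.

An \emph{anchor} of $u$ is a site of $B(u,2\rho)$ that is connected in $\{\phi\ge h_1\}$ to distance $r$ from $u$. Let $x$ be good. Since $m>2r$, property (a) shows that every $u\in m\Z^d\cap B(x,L)$ has an anchor. By (a) and (b), all these anchors are connected in $\{\phi\ge h_2\}\cap B(x,10L)$. Consequently, along any path of good points the anchors are connected in $\{\phi\ge h_2\}$, within distance $10L$ of the path.

\emph{Parts (i) and (ii).} By Lemma~\ref{lem:renorm} and Borel--Cantelli, a.s.\ the bad $*$-circuits around the origin in the coarse plane $L\Z^2\times\{0\}^{d-2}$ stay in a bounded region. So this plane contains an infinite path of good points. Hence $\{\phi\ge h\}$ has an infinite cluster in $\Z^2\times[-10L,10L]^{d-2}$. As $h<h_{**}$ was arbitrary, $h_*=h_{**}$. This proves (i) and (ii).

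\emph{Part (iii): a large connected set.} Let $N$ be large, and let $\mathcal A$ be the event that all bad $*$-clusters meeting $B(3N)$ have diameter at most $\sqrt N$. Then $\prob[\mathcal A]\ge1-Ce^{-N^c}$. For such a cluster $K$, let $\bar K$ be the union of $K$ and the finite nearest neighbour components of its complement in $L\Z^d$. Let $\mathcal M$ be the set of coarse points of $B(3N/2)$ that lie in no $\bar K$. These points are good.

Two sets $\bar K$ are either nested or non-adjacent. So, on $\mathcal A$, every nearest neighbour coarse path in $B(3N/2)$ of diameter greater than $\sqrt N$ visits $\mathcal M$. The points outside $\bar K$ that are $*$-adjacent to $K$ are good, and they form a nearest neighbour connected set \cite{Ti13}. By going around the sets $\bar K$, any two points of $\mathcal M$ can therefore be joined by a path of good points in $B(7N/4)$.

Thus the anchors of the points of $\mathcal M$ all lie in one cluster $\mathcal B$ of $\{\phi\ge h_2\}\cap B(2N)$. This cluster meets $B(N)$, has diameter at least $N$, and meets $B(x,L)$ for every $x\in\mathcal M$.

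\emph{Part (iii): attaching the other clusters.} Let $\mathcal W=\{y:-M\le\phi_y<h_2\}$, and let $\mathcal G$ be the $\sigma$-algebra generated by $\psi$, $\mathcal W$ and the values of $\phi$ outside $\mathcal W$. The set of good points is $\mathcal G$-measurable, and hence so are $\mathcal A$ and $\mathcal M$.

Let $x$ be good and $y\in B(x,L)$. If $y\notin\mathcal W$, then $\phi_y\ge h_2$. If $y\in\mathcal W$, then by (c) and Assumption~\ref{ass:energy},
\[
 \prob\big[\phi_y\ge h\mid\mathcal G,(\phi_z)_{z\ne y}\big]\ge c_M(h_2-h).
\]
Call $B(x,L)$ \emph{full} if $\phi\ge h$ on it. By the chain rule there is $c_3>0$ such that, given $\mathcal G$ and any values of $\phi$ outside $B(x,L)$, this box is full with probability at least $c_3$.

Fix $a\in B(N)$ and let $D=\lceil2\sqrt N\rceil$. Let $\mathcal H_j$ be the event that, within $\{\phi\ge h\}\cap B(a,jD)$, the site $a$ is connected to distance $jD$ but to no full box $B(x,L)\subset B(a,jD)$ with $x\in\mathcal M$. These events decrease in $j$. Let $j\ge1$ with $(j+1)D\le N/4$. Let $V_j$ be the union of the boxes $B(x,L)$, $x\in\mathcal M$, that are contained in the shell $B(a,(j+1)D)\setminus B(a,jD)$.

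On $\mathcal A$, every path crossing this shell meets $V_j$. So on $\mathcal A\cap\mathcal H_{j+1}$, the site $a$ is joined to a neighbour of $V_j$ by a path in $\{\phi\ge h\}\cap B(a,(j+1)D)$ that avoids $V_j$. Condition on $\mathcal G$ and on $\phi$ outside $V_j$. This determines $\mathcal H_j$ and whether such a path exists. If it does, choose a box of $V_j$ adjacent to its endpoint. That box is full with conditional probability at least $c_3$, and then $\mathcal H_{j+1}$ fails. Hence
\[
 \prob[\mathcal A\cap\mathcal H_{j+1}]\le(1-c_3)\prob[\mathcal A\cap\mathcal H_j].
\]

Every full box $B(x,L)$ with $x\in\mathcal M$ meets $\mathcal B$. Take $j=\lfloor\eta N/2D\rfloor$ and sum over $a$. We find that, outside an event of probability $Ce^{-N^c}$, every $a\in B(N)$ whose cluster has diameter at least $\eta N$ is connected to $\mathcal B$ in $\{\phi\ge h\}\cap B(2N)$. This is local uniqueness. The last two assertions of (iii) follow by applying it with $\eta=\frac12$ at the scales $2^jN$, $j\ge0$.
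\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QIP}]
We use two published results. By \cite{Sa17}, as recorded in \cite[Example~1.12]{DNS18}, the axioms \textbf{P1}--\textbf{P3}, \textbf{S1} and \textbf{S2} of \cite{DRS14} imply that large balls in the infinite cluster are $\theta$-very regular for every $\theta\in(0,1)$. This is Assumption~1.3 of \cite{DNS18}. By \cite[Theorem~1.7]{DNS18}, the QFCLT then holds for stationary ergodic conductances with a unique infinite cluster under our moment bounds, provided that $1/p+1/q<2(1-\theta)/(d-\theta)$. The last condition holds for small $\theta$.

It remains to check the axioms for the laws $\prob^u$ of $\{\phi\ge h_*+1-u\}$, with $u$ in an interval $(1,b)$.

Axiom \textbf{P1} is ergodicity under every non-zero shift, which holds for any factor of an i.i.d.\ field. Axiom \textbf{P2} is stochastic monotonicity in $u$, which is clear. Axiom \textbf{S1} asks for the local uniqueness event, with $\ell^1$-diameters and $\eta=\frac1{10}$, to fail with probability at most $\exp(-(\log N)^{1+\Delta})$ for some $\Delta>0$ and large $N$. It follows from Theorem~\ref{thm:sharp}(iii).

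Axiom \textbf{P3} concerns increasing events $A_1,A_2$ that depend on boxes $B(x_i,10L)$ with $|x_1-x_2|\ge KL$. It is satisfied if, for some $\chi>0$, all large $K$, all $L\ge1$ and $u\ge(1+K^{-\chi})\hat u$,
\[
 \prob^{\hat u}[A_1\cap A_2]\le\prob^u[A_1]\prob^u[A_2]+e^{-L^\alpha},
\]
and the same holds for decreasing events with $u$ and $\hat u$ exchanged. Take $\chi=\alpha/4$ and apply Lemma~\ref{lem:approx} with $R=\lfloor KL/4\rfloor$. For large $K$, the restrictions of $\phi^R$ to the two boxes are independent, and $2R^{-\alpha/2}\le K^{-\chi}\le u-\hat u$. The approximation fails somewhere in these boxes with probability at most $CL^de^{-c(KL)^\alpha}$. Both inequalities follow.

Axiom \textbf{S2} asks that $h\mapsto\prob[0\lr{h}\infty]$ be positive and continuous for $h<h_*$. Positivity is clear. Since $\phi_0$ has no atoms, this function is a decreasing limit of continuous non-increasing functions, so it is left continuous. For right continuity we argue as in \cite{vdBK84}. Fix $h<h_2<h_*$. If $0\lr{h}\infty$, then by uniqueness a finite path in $\{\phi\ge h\}$ joins $0$ to the infinite cluster at level $h_2$. Almost surely $\phi>h$ on this path, so $0\lr{h'}\infty$ for some $h'>h$.
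\end{proof}

\section{A localisation inequality on Gaussian space}\label{sec:loc}
\subsection{Setup and preliminaries}
Let $I$ be a finite set and $k\ge1$. Let $\gamma$ be the standard Gaussian measure on $(\R^k)^I$, with points $w=(w_z)_{z\in I}$, and let $\|\cdot\|_p$ be the norm of $L^p(\gamma)$. The Ornstein--Uhlenbeck semigroup is denoted by $(T_t)$. We use the following classical facts, for which we refer to \cite{BGL14,Le01}.

For $t>0$, the operator $T_t$ is compact on $L^2$, and $\nabla T_t$ is bounded on $L^p$ for $1<p<\infty$. On Sobolev functions, $\nabla T_t=e^{-t}T_t\nabla$ and
\begin{equation}\label{eq:cov}
 \Cov(f,T_tg)=\int_t^\infty e^{-s}\int\langle\nabla f,T_s\nabla g\rangle\,\md\gamma\,\md s,\qquad t\ge0 .
\end{equation}
In particular, the Poincar\'e inequality holds with constant one. For $K$-Lipschitz $f$ and Borel sets $A,A'$,
\begin{equation}\label{eq:conc}
 \gamma\Big[f-\int f\,\md\gamma\ge s\Big]\le e^{-s^2/2K^2},\qquad\gamma[A]\,\gamma[A']\le e^{-\dist(A,A')^2/4}.
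\end{equation}
Nelson's hypercontractivity theorem states that
\begin{equation}\label{eq:hyper}
 \|T_tf\|_q\le\|f\|_p\qquad\text{if }p>1\text{ and }q-1\le e^{2t}(p-1).
\end{equation}
It implies $\int fT_sg\,\md\gamma\le\|f\|_p\|g\|_p$ for $p=1+e^{-t}$ and $s\ge t$.

\subsection{Localisation of rare events}
\begin{prop}[localisation inequality]\label{prop:loc}
Let $H\le0$ be a bounded Lipschitz function on $(\R^k)^I$. Suppose that, for some $\lambda,K>0$ and $M\ge1$,
\[
 \gamma[H=0]\ge e^{-\lambda},\qquad|\nabla H|_2\le K,\qquad\sum_{z\in I}|\nabla_zH|_2\le M\quad\text{a.e.}
\]
Let $t\in(0,\frac12]$, $\theta>1$ and $\lambda_0=\lambda/\theta+2t\theta^2K^2$. Then there are a set $J\subset I$ and a measurable map $w\mapsto g(w)$, with $g(w)$ supported on $J$, such that
\[
 |J|\le\Big(\frac{6M}t\Big)^{7/t},\qquad|g|_2^2\le\frac{24(\lambda_0+1)}t,\qquad\int e^{H(w+g(w))}\,\gamma(\md w)\ge e^{-2\lambda_0-5}.
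\]
\end{prop}

\begin{remark}
None of the bounds depends on $|I|$ or $k$. The inequality is useful when $K$ is smaller than $\lambda$ by a power, since then both $\lambda_0$ and $1/t$ can be made smaller than $\lambda$ by a power.
\end{remark}

\begin{proof}
Put $\varrho=e^{-t}$, $p=1+\varrho$ and $u=e^H$. Consider the variational problem
\begin{equation}\label{eq:Gamma}
 \Gamma=\sup\big\{\|T_t(uf)\|_2^2:\ \|f\|_p\le1\big\}.
\end{equation}

\emph{Step 1: a lower bound on $\Gamma$.} Take $f$ proportional to $u^{\theta-1}$. By the spectral theorem and Jensen's inequality,
\[
 \|T_tu^\theta\|_2^2\ge\|u^\theta\|_2^2\exp\Big(-2t\frac{\|\nabla u^\theta\|_2^2}{\|u^\theta\|_2^2}\Big)\ge e^{-2t\theta^2K^2}\int u^{2\theta}\,\md\gamma .
\]
Since $p\le2\theta/(\theta-1)$, we have $\|u^{\theta-1}\|_p^2\le(\int u^{2\theta}\md\gamma)^{1-1/\theta}$. As $\int u^{2\theta}\md\gamma\ge e^{-\lambda}$, it follows that
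\begin{equation}\label{eq:Gammalow}
 \Gamma\ge e^{-\lambda_0}.
\end{equation}

\emph{Step 2: the extremal function.} The operator $T_{t/2}$ is bounded from $L^p$ to $L^2$ by \eqref{eq:hyper}, and it is compact on $L^2$. So $T_t:L^p\to L^2$ is compact, and the supremum in \eqref{eq:Gamma} is attained at some $f\ge0$ with $\|f\|_p=1$. Let $G=uf$. The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
 u\,T_{2t}G=\Gamma f^{\varrho},\qquad\text{that is,}\qquad G=\Gamma^{-1/\varrho}\,u^{1+1/\varrho}\,(T_{2t}G)^{1/\varrho}.
\end{equation}
Hence $G$ is positive and locally Lipschitz. By \eqref{eq:hyper} and the boundedness of $\nabla T_s$, both $T_{2t}G$ and its gradient belong to $L^q$ for all $q<1+\varrho^{-3}$. This includes $q=p/\varrho$. Thus \eqref{eq:EL} and H\"older's inequality show that $\nabla G\in L^p$.

Define a probability measure and a Markov operator by
\[
 \nu=f^p\gamma=\Gamma^{-1}G\,(T_{2t}G)\,\gamma,\qquad Q\psi=\frac{T_{2t}(G\psi)}{T_{2t}G}.
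\]
By the symmetry of $T_{2t}$, the operator $Q$ preserves $\nu$. So it is a contraction of $L^p(\nu)$.

Let $v_z=\nabla_z\log G$. It belongs to $L^p(\nu)$, because $\nabla G\in L^p(\gamma)$ and $u$ is bounded below. Take logarithms in \eqref{eq:EL} and differentiate, using $\nabla T_{2t}=\varrho^2T_{2t}\nabla$. We obtain
\[
 v_z=(1+\varrho^{-1})\nabla_zH+\varrho\,Qv_z .
\]
Therefore
\begin{equation}\label{eq:v}
 \|v_z\|_{L^p(\nu)}\le\frac{1+\varrho^{-1}}{1-\varrho}\,\|\nabla_zH\|_{L^p(\nu)}\le\frac4t\,\|\nabla_zH\|_{L^p(\nu)}.
\end{equation}

\emph{Step 3: $T_tG$ essentially depends on few coordinates.} Let $a_z=\int|\nabla_zH|_2\,\md\nu$, so that $\sum_za_z\le M$. Set
\[
 \eta=(32M^2/t^2)^{-3/t},\qquad J=\{z:a_z>\eta\}.
\]
Then $|J|\le M/\eta\le(6M/t)^{7/t}$.

We have $|\nabla_zT_tG|_2\le T_t(uf|v_z|_2)$. We now use extremality a second time, with $f|v_z|_2$ as a competitor in \eqref{eq:Gamma}. Together with \eqref{eq:v} and $|\nabla_zH|_2\le M$, this gives
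\[
 \|\nabla_zT_tG\|_2^2\le\Gamma\,\|v_z\|_{L^p(\nu)}^2\le\frac{16\Gamma}{t^2}\,(M^{p-1}a_z)^{2/p}\le\frac{16\Gamma M}{t^2}\,a_z^{2/p}.
\]
Since $2/p-1=\tanh(t/2)\ge t/3$,
\[
 \sum_{z\notin J}\|\nabla_zT_tG\|_2^2\le\frac{16\Gamma M^2}{t^2}\,\eta^{t/3}=\frac\Gamma2 .
\]
Let a bar denote integration over the coordinates outside $J$. It commutes with $T_t$. The Poincar\'e inequality in those coordinates, and $\|T_tG\|_2^2=\Gamma$, yield
\begin{equation}\label{eq:junta}
 \|T_t\bar G\|_2^2\ge\Gamma/2 .
\end{equation}

\emph{Step 4: conclusion.} Let $p_0=1+\varrho^2<p$, and define $s$ by $1/s=1/p_0-1/p$. Then $1\le s\le10/t$. The exponent conjugate to $p$ lies in $[2,3]$, and $u\le1$. So H\"older's inequality in the coordinates outside $J$ gives
\[
 \bar G\le\bar u^{1/3}\,\big(\overline{f^p}\big)^{1/p}.
\]
Combine \eqref{eq:Gammalow}, \eqref{eq:junta}, \eqref{eq:hyper} and H\"older's inequality in the coordinates of $J$. The result is
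\[
 \kappa:=\big(\tfrac12e^{-\lambda_0}\big)^{1/2}\le\|T_t\bar G\|_2\le\|\bar G\|_{p_0}\le\|\bar u^{1/3}\|_s .
\]
Since $\bar u\le1$, the closed set $A=\{\bar u\ge(\kappa/2)^3\}\subset(\R^k)^J$ has Gaussian measure at least $\kappa^s/2\ge\exp(-5(\lambda_0+1)/t)$. On $A$ we have $\bar u\ge e^{-2\lambda_0-4}$.

By \eqref{eq:conc}, with probability at least $\frac12$ the squared distance from $(w_z)_{z\in J}$ to $A$ is at most $24(\lambda_0+1)/t$. On this event, let $g(w)$ be a measurable choice of a shortest vector that moves $(w_z)_{z\in J}$ into $A$. Otherwise let $g(w)=0$. Since $g$ depends only on the coordinates in $J$, integrating first over the other coordinates gives
\[
 \int u(w+g(w))\,\gamma(\md w)\ge\tfrac12e^{-2\lambda_0-4}.\qedhere
\]
\end{proof}

\appendix
\section{Verification of the examples}\label{app}
\begin{prop}
The fields in Examples~\ref{ex:GL}--\ref{ex:MA} satisfy the assumptions stated there.
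\end{prop}
\begin{proof}
\emph{Ginzburg--Landau fields.} For $\mu\in(0,1]$ consider the massive Langevin dynamics
\[
 \md\phi^\mu_x(t)=-\Big(\sum_{y\sim x}V'\big(\phi^\mu_x(t)-\phi^\mu_y(t)\big)+\mu\phi^\mu_x(t)\Big)\md t+\sqrt2\,W_x(\md t).
\]
It has a unique stationary tempered solution, which is a translation covariant function of the noise. At a fixed time, this solution is distributed according to the massive Gibbs measure, which is centred and has the symmetries of the lattice; see \cite{FS97,Fu05}.

The difference of the solutions driven by $W+g$ and by $W$ solves a linear parabolic equation with symmetric coefficients in $[c_-,c_+]$ and source $\sqrt2g$. Hence the shift changes $\phi_0^\mu(0)$ by
\[
 \sqrt2\int_0^\infty\sum_ze^{-\mu s}\,p_s(z)\,g(z,-s)\,\md s .
\]
Here $p_s$ is the law at time $s$ of a walk started at $0$ among time-dependent conductances in $[c_-,c_+]$. This proves monotonicity.

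Nash's estimate gives $p_s(z)\le C(1+s)^{-d/2}$, uniformly in the conductances; see \cite{GOS01,DD05}. Since the jump rates are bounded, $\sum_{|z|\ge r}p_s(z)\le e^{-r}$ for $s\le cr$. Therefore
\[
 \int_0^\infty\sum_{|z|\ge r}p_s(z)^2\,\md s\le C(1+r)^{1-d/2}.
\]
By Cauchy--Schwarz, \eqref{eq:local} holds with $\alpha=(d-2)/4$, uniformly in $\mu$.

We now remove the mass. By \eqref{eq:gram}, Lemma~\ref{lem:approx} and the Poincar\'e inequality, $\mean(\phi_0^\mu)^2\le C$, and the average of $\phi^\mu$ over $B(\ell)$ tends to $0$ in $L^2$ as $\ell\to\infty$, uniformly in $\mu$. Let $\mu'\le\mu$ and $D=\phi^\mu-\phi^{\mu'}$. The time derivative of $\mean D_0^2$ vanishes by stationarity. Summation by parts then gives
\[
 c_-\sum_{i=1}^d\mean(D_{e_i}-D_0)^2\le\big|\mean\big[D_0(\mu\phi_0^\mu-\mu'\phi_0^{\mu'})\big]\big|\le C\mu .
\]
So $D_0$ differs from the average of $D$ over $B(\ell)$ by at most $C\ell\sqrt\mu$ in $L^2$. Letting first $\mu\to0$ and then $\ell\to\infty$, we see that $\phi_0^\mu(0)$ converges in $L^2$ to some $F(W)$.

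Cameron--Martin shifts preserve null sets, so Assumption~\ref{ass:field} passes to the limit. The DLR equations pass to the limit as well. The limiting field is thus an ergodic, centred, square integrable Gibbs field. Its gradients have the unique ergodic Gibbs law of zero tilt \cite{FS97}, and they determine the field because its spatial averages vanish. So it is the field of Example~\ref{ex:GL}.

Finally, the conditional density of $\phi_0$ given the other sites is proportional to $\exp(-\sum_{y\sim0}V(\,\cdot-\phi_y))$. Hence Assumption~\ref{ass:energy} holds with $\psi=0$.

\emph{Gaussian fields.} Countably many independent i.i.d.\ Gaussian fields are obtained by integrating the $W_z$ over disjoint unit intervals. For Example~\ref{ex:MA}, Assumption~\ref{ass:field} then follows from Cauchy--Schwarz. If $\sigma>0$, Assumption~\ref{ass:energy} holds with $\psi=k*Z'$, because the conditional law of $\phi_0$ is Gaussian with mean $\psi_0$ and variance $\sigma^2$.

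For Example~\ref{ex:frac} we use a decomposition as in \cite{DGRS23}. With $\tilde P=(I+P)/2$,
\[
 (I-P)^{-s}=\sum_{j\ge0}a_j\tilde P^j,\qquad0<a_j\le C(1+j)^{s-1}.
\]
We have $\tilde P=A_1A_1^T$, where $A_1(x,e)=(4d)^{-1/2}\one_{x\in e}$ for sites $x$ and edges $e$. Hence $\tilde P^j=A_jA_j^T$, with $A_j=\tilde P^{j/2}$ for even $j$ and $A_j=\tilde P^{(j-1)/2}A_1$ for odd $j$. Each $A_j$ is non-negative and has range at most $j$, if an edge is attached to one of its endpoints.

So $\phi=\sum_j\sqrt{a_j}\,A_jZ^j$, with independent i.i.d.\ Gaussian fields $Z^j$ on sites or edges. The squared coefficients of $\phi_0$ at distance at least $r$ sum to at most
\[
 \sum_{j\ge r}a_j\tilde P^j(0,0)\le C(1+r)^{s-d/2}.
\]
This gives Assumption~\ref{ass:field}. The term $j=0$ is i.i.d., so Assumption~\ref{ass:energy} holds with $\psi$ equal to the sum of the other terms.
\end{proof}

\end{document}
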